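\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\pp}{\mathsf p}
\newcommand{\kk}{\mathsf k}
\newcommand{\ff}{\mathsf f}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Error Terms for Counting in Conformal Dynamical Systems]{Error Terms for Asymptotic Counting\\ in Conformal Dynamical Systems}
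\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pollicott and Urba\'nski found the leading term in the counting of preimages and periodic points for conformal graph directed Markov systems over a countable alphabet. We study the error term for analytic systems, a class containing all systems in dimension at least two. For attracting systems we show that a power saving holds if and only if the system is strongly regular and nonlinear. When strong regularity is weakened to finiteness of the Lyapunov exponent we identify the second term of the asymptotics, and we characterize each polynomial rate. For finite parabolic systems nonlinearity turns out to be automatic, and a power saving follows. No doubling, strong separation or non-concentration hypothesis is made.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Short General Introduction}
Take countably many conformal contractions $\phi_e$, $e\in E$, and form their compositions $\phi_\om$. The main theorem of Pollicott and Urba\'nski \cite[Theorem 1.1]{PU} says that the number of words $\om$ with $|\phi_\om'|\ge e^{-T}$ is asymptotic to an explicit multiple of $e^{\de T}$, where $\de$ is the dimension of the limit set. It covers strongly regular D-generic attracting systems and finite parabolic systems, and gives no rate of convergence. A remark near the end of \cite{PU} suggests that error terms in this generality could require delicate additional hypotheses. We show that, for analytic systems, it is enough that a single identity between three periodic multipliers fails, and that this is also necessary.

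Leading terms go back to Lalley \cite{La}. For infinite alphabets see also Kesseb\"ohmer and Kombrink \cite{KK}, and Ivrii and Urba\'nski \cite{IU}, who replace strong regularity by a moment of order $1+\ep$. Power savings come from the method of Dolgopyat \cite{Do}. For finite alphabets it was carried out by Naud \cite{Na} on Cantor sets of the line and by Oh and Winter \cite{OW} for hyperbolic rational maps. The spectral estimates closest to ours are those of Algom, Rodriguez Hertz and Wang \cite{ARW}, for finite planar systems whose limit set lies in no analytic curve, and of Baker, Khalil and Sahlsten \cite{BKS}, for finite strongly separated systems under a uniform non-integrability hypothesis. Infinite alphabets were treated for expanding maps with smooth invariant measures \cite{BV,AGY} and for Kleinian groups with cusps \cite{LP}. A second term of the kind found below appears in the decay of correlations in the work of Sarig \cite{Sa} and Gou\"ezel \cite{Go} and, for semiflows and observables smooth along the flow, of Melbourne and Terhesiu \cite{MT}.

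\subsection{Asymptotic Counting Results}
Let $\cS=\{\phi_e\}_{e\in E}$ be a conformal graph directed Markov system (GDMS) in $\R^d$, with phase space $X$, symbol space $\Sigma=E_A^\infty$ and coding map $\pi$. Definitions are recalled in Section~\ref{s:prel}. We always assume $\de>0$. For $\rho\in\Sigma$ and $\om\rho$ admissible put $\lam_\rho(\om)=-\log|\phi_\om'(\pi\rho)|$. A nonempty word is \emph{periodic} if $\om\om$ is admissible. Then $x_\om=\pi(\om^\infty)$ and $\lam_p(\om)=-\log|\phi'_\om(x_\om)|$. For a Borel set $B\subset X$ let
\begin{align*}
N_\rho(B,T)&=\#\{\om:\ \om\rho\in\Sigma,\ \pi(\om\rho)\in B,\ \lam_\rho(\om)\le T\},\\
N_p(B,T)&=\#\{\om\text{ periodic}:\ x_\om\in B,\ \lam_p(\om)\le T\}.
\end{align*}
We omit $B$ when $B=X$. As in \cite{PU}, $m$ is the $\de$-conformal measure on $\Sigma$, $\mu=\psi m$ is its invariant version, $\widetilde m$ and $\widetilde\mu$ are their images under $\pi$, and $\chi$ is the Lyapunov exponent of $\mu$. We use three further notions.
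\begin{itemize}
\item An attracting system is \emph{analytic} if $d\ge2$, or if $d=1$ and its maps extend to uniformly contracting injective holomorphic maps between fixed connected complex neighbourhoods of the phase intervals.
\item $\cS$ is \emph{nonlinear} if $\lam_p(\om\tau)\ne\lam_p(\om)+\lam_p(\tau)$ for some two periodic words with the same first letter.
\item $B$ is \emph{thin-bordered} if the $r$-neighbourhood of its boundary in $X$ has $\widetilde m$-measure $O(r^\gamma)$ for some $\gamma>0$. An example is $B=X$.
\end{itemize}

\begin{thm}[Criterion for a Power Saving]\label{t:power}
For a finitely irreducible analytic attracting conformal GDMS $\cS$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\cS$ is strongly regular and nonlinear.
\item[(b)] There are $\ep,c>0$ and numbers $c(\rho)$ such that, uniformly in $\rho\in\Sigma$,
$$N_\rho(T)=c(\rho)e^{\de T}+O(e^{(\de-\ep)T}),\qquad N_p(T)=ce^{\de T}+O(e^{(\de-\ep)T}).$$
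\end{enumerate}
In this case, for every thin-bordered $B$ there is $\ep>0$ such that, uniformly in $\rho$,
\begin{align}
N_\rho(B,T)&=\frac{\psi(\rho)}{\de\chi}\widetilde m(B)e^{\de T}+O(e^{(\de-\ep)T}),\label{e:pre}\\
N_p(B,T)&=\frac{1}{\de\chi}\widetilde\mu(B)e^{\de T}+O(e^{(\de-\ep)T}).\label{e:per}
\end{align}
\end{thm}

Beyond strong regularity the error is governed by the strongly contracting letters, through
$$R(T)=\sum_{e\in E}\mu[e]\,\big(-\log\|\phi_e'\|_\infty-T\big)_+ .$$
A \emph{gauge} is a non-increasing function $w:[0,\infty)\to(0,\infty)$ tending to $0$, with $w(T)=O(w(2T))$ and $R=O(w)$. If $\chi<\infty$, then $T^{-1}\int_0^TR$ is a gauge.

\begin{thm}[Two-Term Formula]\label{t:two}
Let $\cS$ be a finitely irreducible analytic attracting conformal GDMS which is regular and nonlinear, with $\chi<\infty$. For every gauge $w$ and every thin-bordered $B$, uniformly in $\rho$,
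\begin{align*}
\frac{N_\rho(B,T)}{e^{\de T}}&=\frac{\psi(\rho)}{\de\chi}\widetilde m(B)\Big(1+\frac{R(T)}\chi\Big)+o(w(T)),\\
\frac{N_p(B,T)}{e^{\de T}}&=\frac{1}{\de\chi}\widetilde\mu(B)\Big(1+\frac{R(T)}\chi\Big)+o(w(T)).
\end{align*}
If $\widetilde m(B)>0$ and $\beta>0$, then either counting function has relative error $O(T^{-\beta})$ with respect to its leading term if and only if $R(T)=O(T^{-\beta})$.
\end{thm}

If $R$ is regularly or slowly varying one may take $w=R$, and the relative error is then asymptotic to $R(T)/\chi$.

A parabolic system has a set $\Omega$ of parabolic letters $a$, with fixed points $x_a$ and indices $p_a$, and an associated attracting system $\cS^*$. As in \cite[\S9]{PU} we work with $\cS^*$ finitely irreducible, which is automatic for iterated function systems. We call $\cS$ \emph{analytic} if $d\ge2$, or if $d=1$, $\cS^*$ is analytic and each parabolic $\phi_a$ is real-analytic away from $x_a$. The words $a^n$, $a\in\Omega$, have multiplier $1$ and are left out of $N_p$.

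\begin{thm}[Parabolic Systems]\label{t:par}
Let $\cS$ be a finite analytic parabolic conformal GDMS as above, and let $B$ be thin-bordered.
\begin{enumerate}
\item[(a)] Formula \eqref{e:pre} holds for each $\rho$ not ending in $a^\infty$, $a\in\Omega$.
\item[(b)] Formula \eqref{e:per} holds if $\de>2p_a/(p_a+1)$ for all $a\in\Omega$ with $x_a\in\overline B$.
\item[(c)] Let $p=\max p_a$. If $\de=2p/(p+1)$, then $N_p(T)\asymp Te^{\de T}$. If $\de<2p/(p+1)$, then $N_p(T)\asymp e^{2pT/(p+1)}$.
\end{enumerate}
\end{thm}

Diameters are counted with a power saving in Theorem~\ref{t:diam} and Remark~\ref{r:diam}. The proofs have four steps.
\begin{enumerate}
\item Nonlinearity is shown to be visible in every cylinder, at the scale of that cylinder. A mean curvature argument replaces the usual non-concentration hypothesis (Section~\ref{s:non}).
\item Dolgopyat's argument is run on cylinders. A stopping time argument replaces the doubling property, and needs only $\chi<\infty$ (Section~\ref{s:dol}).
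\item The localized Poincar\'e series are inverted, by a contour shift or in a weighted Wiener algebra (Section~\ref{s:poin}).
\item The estimates are summed over cylinders (Sections~\ref{s:mult}--\ref{s:parcount}).
\end{enumerate}

The results have limits. The exponent $\ep$ is not explicit. If $R$ decays faster than all powers but not exponentially, we obtain the same two properties for the error, but not its exact size. For smooth non-analytic maps of the line the criterion of Theorem~\ref{t:power} is false, and we give only a sufficient condition (Remark~\ref{r:line}).

\subsection{Examples}
The Manneville--Pomeau maps $x+x^{1+\alpha}$ (mod $1$) are covered by Theorem~\ref{t:par} for every $\alpha>0$, with $\de=1$ and $p=\alpha$. Indeed, on a narrow sector around $(0,\infty)$ the map $z+z^{1+\alpha}$ has derivative of real part greater than $1$, and its image contains the sector. So $\cS^*$ is analytic. The Apollonian system is also covered; for circle counting a power saving was already known there \cite{LO}.

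For Theorem~\ref{t:two}, take $1/(x+2)$ and $1/(x+3)$ on $[0,1]$. The digit words $2$ and $23$ show nonlinearity. Add similarities with disjoint images in $[1/2,1]$ and ratios $cn^{-2}(\log n)^{-2\beta-4}$, $n\ge2$, with $c$ chosen so that the pressure vanishes at $1/2$. Then $\de=1/2$ and $R(T)\asymp T^{-\beta}$, so the error has exact order $e^{T/2}T^{-\beta}$.

\part{Attracting Conformal Graph Directed Markov Systems}

\section{Attracting GDMSs; Preliminaries}\label{s:prel}

We take the following from \cite{MU} and \cite[\S\S2--4]{PU}. The space $X$ is a finite disjoint union of compact connected sets $X_v\subset\R^d$, each the closure of its interior and contained in an open connected set $W_v$. The maps $\phi_e:W_{t(e)}\to W_{i(e)}$ are injective and conformal, send $X_{t(e)}$ into $X_{i(e)}$, and satisfy $|\phi_e'|\le\ka<1$, the open set condition and a H\"older distortion condition. Words are admissible for a matrix $A$, where $A_{ef}=1$ implies $t(e)=i(f)$. \emph{Finite irreducibility} means that any two letters can be joined by a word from a fixed finite set. We write $\phi_\om(X)$ for $\phi_\om(X_{t(\om)})$.

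Put $r_\om=\sup_{X_{t(\om)}}|\phi_\om'|$ and $\ell(\om)=-\log r_\om$, with $r_\emptyset=1$. The pressure is $\mathrm P(s)=\lim n^{-1}\log\sum_{|\om|=n}r_\om^s$. It is positive or infinite for $s<\de$, and $\mathrm P(\de)\le0$. The system is \emph{regular} if $\mathrm P(\de)=0$. It is \emph{strongly regular} if $\sum_er_e^s<\infty$ for some $s<\de$, which implies regularity and $\chi<\infty$. It is \emph{D-generic} if the numbers $\lam_p(\om)$ lie in no cyclic subgroup of $\R$.

There are $K\ge1$ and $\alpha\in(0,1]$ such that $\diam\phi_\om(X)\le Kr_\om\le K\ka^{|\om|}$ and
\begin{gather}
0\le\ell(\om\tau)-\ell(\om)-\ell(\tau)\le K,\qquad 0\le\lam_x(\om)-\ell(\om)\le K,\label{e:add}\\
|\lam_x(\om)-\lam_y(\om)|\le Kr_{x\wedge y}^\alpha\qquad(x_1=y_1).\label{e:dist}
\end{gather}
Here $x\wedge y$ is the common initial block. For analytic systems $\alpha=1$. In fact Koebe's theorem ($d\le2$) or Liouville's theorem ($d\ge3$) gives, on a fixed neighbourhood of $X$,
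\begin{equation}\label{e:koebe}
\|D^j\phi_\om\|\le C_jr_\om,\qquad\|D^j\log|\phi'_\om|\|\le C_j\qquad(j\ge1).
\end{equation}

Suppose for the rest of this section that $\cS$ is regular. Then $m[\tau]=\int_{\{\tau x\in\Sigma\}}e^{-\de\lam_x(\tau)}dm(x)$, the probability $\mu$ is ergodic for the shift $\sigma$, and $\log\psi$ is bounded and H\"older. The numbers
$$\pp_x(\om)=e^{-\de\lam_x(\om)}\psi(\om x)/\psi(x)$$
add up to $1$ over the words of a given length which may precede $x$. Moreover $\pp_x(\om)\asymp m[\om]\asymp\mu[\om]\asymp r_\om^\de$. Letting the length tend to infinity in the identity $\sum\pp_x(\om)=1$ shows that $\log\psi$ obeys a bound like \eqref{e:dist}. So, enlarging $K$, \eqref{e:dist} also holds for $\log\pp_x(\om)$. We have $\chi=\int\lam\,d\mu$, where $\lam(x)=\lam_{\sigma x}(x_1)$. An infinite word has boundedly many prefixes with $\ell$ in a given unit interval, so
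\begin{equation}\label{e:window}
\sum_{u\le\ell(\om)\le u+1}r_\om^\de\le C\qquad(u\in\R).
\end{equation}

Let $\theta=\ka^\alpha$, let $V(f)=\sup_{x_1=y_1}|f(x)-f(y)|\theta^{-|x\wedge y|}$, and let $\cH$ be the Banach space with norm $\|f\|=\|f\|_\infty+V(f)$. The normalized complex Ruelle--Perron--Frobenius operators are given by
$$\cL_z^nf(x)=\sum_{|\om|=n}\pp_x(\om)e^{-z\lam_x(\om)}f(\om x),\qquad\re z\ge0.$$
The number $1$ is a simple isolated eigenvalue of $\cL_0$, with projection $\Pi f=\int f\,d\mu$. The distortion bounds give, for real $t$ and $n\ge1$, the inequality $\|\cL^n_{it}f\|_\infty\le\|f\|_\infty$ and
\begin{equation}\label{e:LY}
\begin{aligned}
V(\cL_{it}^nf)&\le C(1+|t|)\|f\|_\infty+\theta^nV(f),\\
\|\cL_{it}^nf\|_\infty&\le C\|f\|_{L^1(\mu)}+C\theta^nV(f).
\end{aligned}
\end{equation}
For $\re z>0$ the spectral radius is at most $\ka^{\re z}$. In the strongly regular case there is $\ep_0\in(0,1)$ such that $\cL_z$ is holomorphic near the strip $|\re z|\le\ep_0$, and $\|\cL_z^n\|\le C^n(1+|z|)$ there.

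\section{Nonlinearity; A Dichotomy}\label{s:non}

\begin{dfn}\label{d:unl}
$\cS$ is \emph{uniformly nonlinear} if \eqref{e:dist} holds with $\alpha=1$ and there are $c_0\in(0,1]$, a finite set $\mathcal U$ of words of a common length $q_0$ and, for each large $N$, a finite set $\mathcal A_N$ of words of length $N$, with the following property. For every nonempty word $\om$ there are $a,b\in\mathcal A_N$ and $u,u'\in\mathcal U$ such that $a\om u$ and $b\om u'$ are admissible and
\begin{equation}\label{e:unl}
|\lam_x(a)-\lam_x(b)-\lam_y(a)+\lam_y(b)|\ge c_0r_\om\qquad(x\in[\om u],\ y\in[\om u']).
\end{equation}
\end{dfn}

Fix a letter $e_0$, put $v=i(e_0)$, and let $\cG$ be the semigroup of periodic words beginning with $e_0$.

\begin{prop}\label{p:dich}
Let $\cS$ be finitely irreducible and analytic. Either $\cS$ is uniformly nonlinear, or there is a real-analytic $F$ on $W_v$ such that
\begin{equation}\label{e:cob}
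\log|\phi_g'|+F\circ\phi_g-F\quad\text{is constant on $W_v$ for every }g\in\cG.
\end{equation}
In particular, if $\cS$ is nonlinear then it is uniformly nonlinear.
\end{prop}

\begin{proof}
The constant in \eqref{e:cob} equals $-\lam_p(g)$ and is additive in $g$. As $e_0$ is arbitrary, the last assertion follows from the first. If $d=1$ we work with the complex extensions, so we may assume $d\ge2$.

Let $J_0$ be the closure of $\pi[e_0]$. It is infinite, because $\de>0$ and $A$ is irreducible. We have $\phi_g(J_0)\subset J_0$ for $g\in\cG$, and each neighbourhood of a point of $J_0$ contains some $\phi_g(X_v)$. Fix $z_0\in J_0$. For a left-infinite concatenation $a=\cdots g_2g_1$ of elements of $\cG$ put
$$F_a(z)=\lim_{n\to\infty}\big(\log|\phi'_{g_n\cdots g_1}(z)|-\log|\phi'_{g_n\cdots g_1}(z_0)|\big).$$
By \eqref{e:koebe} the limit exists locally uniformly on $W_v$, together with gradients, and
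\begin{equation}\label{e:Fag}
F_{ag}=F_a\circ\phi_g+\log|\phi_g'|+\text{const}.
\end{equation}
If $d=2$, then $F_a$ is harmonic. If $d\ge3$, it is zero or of the form $c-2\log|z-z_a|$, and so is determined by its gradient at one point. Hence, if all the $\nabla F_a$ agree on $J_0$, then all the $F_a$ agree on $W_v$, and \eqref{e:Fag} gives \eqref{e:cob}.

Otherwise some $\Delta=F_a-F_b$ has nonzero gradient at a point of $J_0$. Replacing $a,b$ by $ag,bg$ for a suitable $g$, we may assume that $\nabla\Delta\neq0$ on all of $X_v$. Let $\mathcal M$ be a smooth embedded submanifold of $W_v$ of least dimension containing $J_0$. It need not be closed or connected, and it may be open. Its dimension is positive.

\smallskip\noindent\emph{Claim 1. If a smooth function on an open part of $\mathcal M$ vanishes on $J_0$, then so do its first and second derivatives.}

If its differential were nonzero at $z\in J_0$, its zero set near $z$ would be a submanifold of smaller dimension containing some $\phi_g(J_0)$. The preimage under $\phi_g$ would contradict minimality. Now apply the same reasoning to the first derivatives in a chart.

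\smallskip\noindent\emph{Claim 2. For all $a',b'$, the vector $\nabla(F_{a'}-F_{b'})$ is tangent to $\mathcal M$ at each $z\in J_0$.}

Compose local defining functions of $\mathcal M$ at $\phi_g(z)$ with $\phi_g|_{\mathcal M}$ and apply Claim 1. It follows that $\phi_g(\mathcal M)$ and $\mathcal M$ have the same tangent space and second fundamental form at $\phi_g(z)$. Let $H$ be the normalized mean curvature vector of $\mathcal M$, and let $\perp$ denote the normal component. In the metric $e^{2f}|dz|^2$ the mean curvature vector is $e^{-2f}(H-(\nabla f)^\perp)$. Taking $f=\log|\phi_g'|$ we obtain
$$\big|H(z)-(\nabla\log|\phi_g'|)^\perp(z)\big|=|\phi_g'(z)|\,|H(\phi_gz)|.$$
Since $H$ is bounded on the compact set $J_0$, the right side tends to $0$ as $|g|\to\infty$. So $(\nabla F_{a'})^\perp(z)=H(z)$ for every $a'$, which proves the claim.

\smallskip\noindent\emph{Claim 3. There is $c>0$ with $\osc_{J_0}(\Delta\circ\phi_g)\ge cr_g$ for all $g\in\cG$.}

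By \eqref{e:koebe} the functions $\Theta_g=(\Delta\circ\phi_g-\Delta(\phi_gz_0))/r_g$ are bounded in every $C^j$ near $X_v$. By \eqref{e:Fag} and Claim 2 their gradients on $J_0$ are tangent to $\mathcal M$, and these gradients are bounded away from zero. If the claim failed, a limit of the $\Theta_g$ would vanish on $J_0$ and have there a nonzero differential along $\mathcal M$. This contradicts Claim 1.

\smallskip
The $\Theta_g$ are equicontinuous. So Claim 3 holds, with $c/2$, after replacing $J_0$ by $\pi(\mathcal Z)$ for a fixed finite set $\mathcal Z\subset[e_0]$. Given $\om$, choose connecting words $\gamma,\gamma'$ from a fixed finite set so that $g=e_0\gamma\om\gamma'\in\cG$. Then $r_g\asymp r_\om$. Choose $\xi,\xi'\in\mathcal Z$ realizing the oscillation. Let $a_N,b_N$ consist of the last $N$ letters of $ae_0\gamma$ and $be_0\gamma$.

Consider the left side of \eqref{e:unl} for $a_N,b_N$, $x=\om\gamma'\xi$ and $y=\om\gamma'\xi'$. As $N\to\infty$ it tends to $|\Delta(\phi_g\pi\xi)-\Delta(\phi_g\pi\xi')|\ge c'r_\om$. By \eqref{e:dist} it is within $2K\ka^Nr_\om$ of this limit. Changing $x$ and $y$ beyond their first $|\om|+q_0$ letters alters it by at most $4K\ka^{q_0}r_\om$. It remains to take $q_0$ and $N$ large, and to let $u,u'$ be the first $q_0$ letters of $\gamma'\xi$ and $\gamma'\xi'$.
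\end{proof}

\begin{rem}\label{r:line}
The asymptotic formulae of Theorems~\ref{t:power} and \ref{t:two} use analyticity and nonlinearity only through Definition~\ref{d:unl}. They therefore hold for $C^2$ systems on the line with $\sup_e\|\phi_e''/\phi_e'\|_\infty<\infty$, provided $F_a'\ne F_b'$ somewhere on $J_0$ for some $a,b$. In that case Claim 3 follows from the mean value theorem.

Nonlinearity alone does not suffice for smooth maps. On $[0,1]$ take $\phi_1(x)=x/3$ and a smooth $\phi_2$, close to $(x+2)/3$ and fixing $1$, with slope $1/3$ on $[0,0.8]$ and a different constant slope on $[0.85,1]$. Then $\lam_p(221)\ne\lam_p(2)+\lam_p(21)$. But $\lam_p$ takes only $O(T^2)$ values below $T$, whereas a power saving would force all jumps of $N_p$ up to $T$ to be $O(e^{(\de-\ep)T})$.
\end{rem}

\section{Complex Ruelle--Perron--Frobenius Operators; High Frequencies}\label{s:dol}

\begin{thm}\label{t:dol}
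Let $\cS$ be finitely irreducible, regular and uniformly nonlinear, with $\chi<\infty$. There are $C,c>0$ such that
$$\|\cL_{it}^n\|\le C|t|\,e^{-cn/\log(2+|t|)}\qquad(|t|\ge1,\ n\ge0).$$
If $\cS$ is strongly regular, there is also $\ep>0$ such that $\|\cL^n_{s+it}\|\le Ct^2e^{-cn}$ for $|s|\le\ep$ and $|t|\ge2$.
\end{thm}

The cancellation mechanism is Dolgopyat's. Local norms of the kind used below occur in Dyatlov and Jin \cite{DJ}, and the use of recurrence to the region of cancellation is in the spirit of Tsujii and Zhang \cite{TZ}.

By conjugation we may take $t\ge1$. Put $L=\log(2Kt)$. The \emph{stopping word} $\om(x)$ is the shortest prefix of $x$ with $\ell\ge L$, and its \emph{overshoot} is $\ell(\om(x))-L$.

\begin{lem}\label{l:over}
Let $\xi\xi'$ be an admissible word with $\ell(\xi')<L$. Conditionally on $x\in[\xi\xi']$, the $\mu$-probability that $\om(\sigma^{|\xi|}x)$ has overshoot greater than $y$ is at most $CR(y-C)$. The constant does not depend on $t,\xi,\xi'$.
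\end{lem}

\begin{proof}
Write the stopping word as $\xi'\tau e$. Its conditional probability is at most $Cr_\tau^\de r_e^\de$. By \eqref{e:add}, an overshoot greater than $y$ confines $\ell(\tau)$ to an interval of length $\ell(e)-y+2K$. Sum over $\tau$ by \eqref{e:window}, and then over $e$.
\end{proof}

Since $\chi<\infty$, we have $R(y)\to0$. Fix $M>0$ with $CR(M-C)\le1/2$, and call a stopping word \emph{good} if its overshoot is at most $M$. Put $\beta=c_0e^{-M}/2K$. Then fix $N$ as in Definition~\ref{d:unl}, so large that
\begin{equation}\label{e:N}
64\ka^N\le\beta,\qquad N\log(1/\ka)>M+K+\max_{u\in\mathcal U}\ell(u).
\end{equation}
None of these choices depends on $t$. For a nonempty word $\om$ define
$$|f|_\om=\max\Big\{\sup_{[\om]}|f|,\ \sup_{x\ne y\in[\om]}\frac{|f(x)-f(y)|}{8Kt\,r_{x\wedge y}}\Big\}.$$
This does not increase when $\om$ is extended.

\begin{lem}\label{l:canc}
There is $\gamma\in(0,1)$, independent of $t$ and $f$, such that for every stopping word $\om$ and every $x\in[\om]$,
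$$|\cL^N_{it}f|_\om^2\le e^{1/t}\sum_{|a|=N}\pp_x(a)|f|_{a\om}^2.$$
If $\om$ is good, then for some $u\in\mathcal U$ with $\om u$ admissible, $|\cL_{it}^Nf|^2_{\om u}$ is at most $1-\gamma$ times the right side, for all $x\in[\om]$.
\end{lem}

\begin{proof}
Let $h=\cL_{it}^Nf$, $\bar\pp(a)=\sup_{x\in[\om]}\pp_x(a)$, $S_a=\bar\pp(a)|f|_{a\om}$ and $S=\sum_aS_a$. Since $2Ktr_\om\le1$, we have $\bar\pp(a)\le e^{1/2t}\pp_x(a)$. On $[\om]$ we have $|h|\le S$ and
$$|h(x)-h(y)|\le S\,(2Kt+8Kt\ka^N)\,r_{x\wedge y}.$$
So the second entry in $|h|_\om$ is at most $S/2$. The first assertion follows from the Cauchy--Schwarz inequality.

Let $\om$ be good and take $a,b,u,u'$ from Definition~\ref{d:unl}. On $[\om]$ the function $x\mapsto f(ax)$ oscillates by at most $4\ka^N|f|_{a\om}$, and likewise for $b$. If $|f(ax)|\le\frac12|f|_{a\om}$ at one point of $[\om]$, then $|h|\le S-S_a/4$ on $[\om]$. The same holds for $b$.

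In the remaining case the arguments of $f(ax)$ and $f(bx)$ each vary by at most $16\ka^N\le\beta/4$ on $[\om]$. The left side of \eqref{e:unl}, multiplied by $t$, lies in $[\beta,1]$. So the oriented angle between the terms of $h$ indexed by $a$ and $b$ changes by an amount in $[\beta/2,3/2]$ between any point of $[\om u]$ and any point of $[\om u']$. Hence on one of these cylinders, say $[\om u]$, the two terms make an angle at least $\beta/4$ throughout. There
$$|h|\le S-\gamma_0\min(S_a,S_b),\qquad\gamma_0=\tfrac12(1-\cos(\beta/4))\le\tfrac14.$$
In every case $|h|_{\om u}\le S-\gamma_0S_{a_*}$ for some $a_*\in\{a,b\}$. Apply Cauchy--Schwarz again, and note that $\pp_x(a_*)$ is bounded below because $\mathcal A_N$ is finite.
\end{proof}

\begin{lem}\label{l:L2}
There are numbers $\ep_k\to0$, independent of $t$, such that
$$\int|\cL_{it}^{Nk}f|^2d\mu\le e^{k/t}\ep_k\sup_{e\in E}|f|_e^2.$$
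If $\cS$ is strongly regular, they decay exponentially.
\end{lem}

\begin{proof}
Let $\om'(x)$ be the shortest prefix of $x$ with $\ell\ge L+N\log(1/\ka)$, and put $\Phi_j(x)=|\cL_{it}^{Nj}f|^2_{\om'(x)}$. The word $\om'(x)$ extends $\om(x)$, and $a\om(x)$ extends $\om'(ax)$ when $|a|=N$. If $\om$ is good, $u\in\mathcal U$ and $x\in[\om u]$, then $\om'(x)$ extends $\om u$ by \eqref{e:N}. Lemma~\ref{l:canc} therefore gives
$$\Phi_j\le e^{1/t}(1-\gamma1_{Z_j})\,\cL_0^N\Phi_{j-1}\qquad(j\ge1),$$
where $Z_j$ is a union of cylinders $[\om u]$, $u\in\mathcal U$, one for each good $\om$. As $\cL_0$ is dual to composition with $\sigma$,
$$\int\Phi_k\,d\mu\le e^{k/t}\|\Phi_0\|_\infty I_k,\qquad I_k=\int\prod_{j=1}^k\big(1-\gamma1_{Z_j}\circ\sigma^{Nj}\big)d\mu.$$

To estimate $I_k$, reveal the letters of a $\mu$-random $x$ one at a time. The integers $n_j=Nj+|\om(\sigma^{Nj}x)|$ are stopping times, and they are non-decreasing in $j$ by \eqref{e:add}. Put $\nu_0=0$. Let $j_i$ be the least $j\ge1$ with $n_j>\nu_{i-1}$, and let $\nu_i=n_{j_i}+q_0$. The $j_i$ increase strictly, and $j_i$ is known at time $\nu_{i-1}$. Call trial $i$ a success if $\sigma^{Nj_i}x\in Z_{j_i}$. This is known at time $\nu_i$.

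Let $O_i$ be the overshoot of $\om(\sigma^{Nj_i}x)$. Lemma~\ref{l:over} applies to $O_i$ conditionally on the first $\max(\nu_{i-1},Nj_i)$ letters. So, given the past, the stopping word is good with probability at least $1/2$. The next $q_0$ letters then form the prescribed $u$ with probability bounded below. Thus each trial succeeds with conditional probability at least some $c_1>0$, and
\begin{equation}\label{e:Ik}
I_k\le(1-c_1\gamma)^i+\mu\{j_i>k\}\qquad\text{for every }i\geq1.
\end{equation}

Let $\tau_i$ be the word formed by the $q_0$ letters ending at $\nu_i$, and let $j=j_{i+1}-1$. Since $n_j\le\nu_i$, and each block of $N$ letters has $\ell\ge1$, we get from \eqref{e:add}
$$L+(j-j_i)\le\ell(x_{Nj_i+1}\cdots x_{\nu_i})\le L+O_i+\ell(\tau_i)+K.$$
So $j_{i+1}-j_i\le1+K+O_i+\ell(\tau_i)$, while $j_1=1$. These increments are tight, uniformly in $t$. Letting $k\to\infty$ and then $i\to\infty$ in \eqref{e:Ik} proves the first assertion.

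Under strong regularity $R$ decays exponentially, and the increments have a uniformly bounded conditional exponential moment. Then $\mu\{j_i>k\}\le C^ie^{-ck}$, and we take $i$ to be a small multiple of $k$.
\end{proof}

\begin{lem}\label{l:eig}
Let $\cS$ be finitely irreducible and regular, and let $t\in\R$. Each spectral value $\varpi$ of $\cL_{it}$ with $|\varpi|=1$ is an eigenvalue, and $\varpi^j$ is an eigenvalue of $\cL_{ijt}$ for all $j\ge1$. If $\cS$ is D-generic and $t\ne0$, then $\varpi\ne1$.
\end{lem}

\begin{proof}
The unit ball of $\cH$ is totally bounded in $L^1(\mu)$. By \eqref{e:LY}, $\|\cL_{it}^{2n}f\|\le C_t(\|f\|_{L^1}+\theta^n\|f\|)$. Hennion's theorem \cite{He} then bounds the essential spectral radius by $\theta^{1/2}$. So $\cL_{it}f=\varpi f$ for some $f\ne0$. The inequality $|f|\le\cL_0|f|$ is an equality, as both sides have the same integral. Hence $|f|$ is constant, and convexity gives $e^{-it\lam}f=\varpi f\circ\sigma$. Now take powers of this identity, or multiply it along periodic orbits.
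\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dol}]
Put $\|f\|_t=\|f\|_\infty+V(f)/t$. By \eqref{e:LY} the powers of $\cL_{it}$ are uniformly bounded in this norm. Let $\|f\|_t\le1$ and $t\ge2$. Let $n$ be least with $\theta^n\le t^{-2}$, and let $k=\lceil\log t\rceil$.

There is $f_0$, constant on cylinders of length $n$, with $\|f_0\|_\infty\le1$ and $\|f-f_0\|_\infty\le1/t$. By \eqref{e:dist}, $\sup_e|\cL_{it}^nf_0|_e\le C$. Lemma~\ref{l:L2} gives $\|\cL_{it}^{n+Nk}f\|_{L^1}\le C\ep_k^{1/2}+1/t$. Apply the second and then the first inequality of \eqref{e:LY}. The result is
$$\|\cL_{it}^{3n+Nk}\|_t\le C(\ep_k^{1/2}+1/t),\qquad 3n+Nk\asymp\log t.$$
For large $t$ this is at most $1/2$. Under strong regularity it is at most $t^{-c'}$ for some $c'\in(0,1)$. Iterating gives, for large $t$, the first estimate of the theorem, and $\|\cL_{it}^j\|\le Ct^2e^{-cj}$ in the strongly regular case.

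By Lemma~\ref{l:eig}, $\cL_{it}$ then has spectral radius less than $1$ for every $t\ne0$. By continuity in $t$ and compactness, both estimates extend to all $|t|\ge1$.

Finally assume strong regularity and $|t|\ge2$. For a large constant $C'$, the subharmonic function $j^{-1}\log(\|\cL_z^j\|/C't^2)$ is at most $C$ on the disc $|z-it|\le\ep_0$, and at most $-c$ on its vertical diameter. By the two-constants theorem it is at most $-c/2$ on a concentric disc whose radius does not depend on $j$ or $t$.
\end{proof}

\section{Localized Poincar\'e Series}\label{s:poin}

Here $\cS$ is finitely irreducible and regular, $\chi<\infty$, and $w$ is a gauge. For a word $\tau$ let $N_\rho(\tau,T)$ count the words $\om$ with $\tau\om\rho\in\Sigma$ and $\lam_\rho(\tau\om)\le T$. Define $\cE=\cE_{\rho,\tau}$ by
\begin{equation}\label{e:defE}
N_\rho(\tau,T)=\frac{\psi(\rho)m[\tau]}{\de\chi}\,e^{\de T}\big(1+\cE(T-\ell(\tau))\big).
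\end{equation}

\begin{thm}\label{t:cyl}
The functions $\cE$ are uniformly bounded. As $T\to\infty$, uniformly in $\rho$ and $\tau$:
\begin{enumerate}
\item[(a)] $\cE(T)\to0$ if $\cS$ is D-generic;
\item[(b)] $\cE(T)=R(T)/\chi+o(w(T))$ if $\cS$ is uniformly nonlinear;
\item[(c)] $\cE(T)=O(e^{-\ep T})$ for some $\ep>0$ if $\cS$ is uniformly nonlinear and strongly regular.
\end{enumerate}
\end{thm}

We first express the problem in terms of operators. Put $u_\om=\lam_\rho(\tau\om)-\ell(\tau)$, which lies in $[\ell(\om),\ell(\om)+2K]$. Let $U$ be the sum over $\om$ of the point masses $e^{-\de u_\om}/\psi(\rho)$ at $u_\om$. By \eqref{e:window}, $U$ gives uniformly bounded mass to unit intervals. Its Laplace transform is the normalized localized Poincar\'e series
\begin{equation}\label{e:eta}
\eta(z)=\sum_{n\ge0}\cL_z^ng_z(\rho),\qquad g_z(x)=1_{\{\tau x\in\Sigma\}}\frac{e^{-(\de+z)(\lam_x(\tau)-\ell(\tau))}}{\psi(x)}.
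\end{equation}
The map $z\mapsto g_z\in\cH$ is entire, and $\|g_z\|\le C(1+|z|)$ on vertical strips, uniformly in $\tau$. Put $c_\tau=\Pi g_0/\chi=m[\tau]r_\tau^{-\de}/\chi\asymp1$ and $\kk(u)=e^{-\de u}1_{\{u\ge0\}}$. Then
$$1+\cE=(\de/c_\tau)\,U*\kk,$$
so $\cE$ is bounded. Fix a smooth probability density $\varrho$ supported in $[-1,1]$, and let $\varrho_h(u)=\varrho(u/h)/h$. Since $e^{\de T}U*\kk(T)$ is non-decreasing,
\begin{equation}\label{e:sand}
e^{-2\de h}\,U*\kk*\varrho_h(T-h)\le U*\kk(T)\le e^{2\de h}\,U*\kk*\varrho_h(T+h).
\end{equation}

To isolate the pole, put
$$\Lambda(z)=(I-\cL_z)(I-\Pi+z^{-1}\Pi)=(I-\cL_z)(I-\Pi)+z^{-1}(\cL_0-\cL_z)\Pi.$$
For bounded $z$ with $\re z\ge0$, the letter $e$ contributes $O(r_e^\de(1+\ell(e)))$ to this expression. So $\Lambda$ is continuous on $\re z\ge0$, and $\Lambda(0)f=(I-\cL_0)f+(\Pi f)\cL_0\lam$. Since $\Pi\Lambda(0)=\chi\Pi$ and $I-\cL_0$ is invertible on $\ker\Pi$, the operator $\Lambda(0)$ is invertible. In each case of the theorem $\Lambda(it)$ is also invertible for $t\ne0$, by Section~\ref{s:dol}. We have
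\begin{equation}\label{e:fact}
(I-\cL_z)^{-1}=(I-\Pi+z^{-1}\Pi)\Lambda(z)^{-1},\qquad\Pi\Lambda(0)^{-1}=\Pi/\chi.
\end{equation}

Let $Q(T)=\mu\{\ell(x_1)>T\}$, so that $R(T)=\int_T^\infty Q$. The gauge satisfies $w(T/j)\le Cj^Cw(T)$ for $j\ge1$, and so decays at most polynomially. Also $Q(T)\le2R(T/2)/T\le Cw(T)/T$. Consequently
\begin{gather}
R(T+u)=R(T)+o(w(T))\qquad\text{when }u=o(T),\label{e:Rslow}\\
\mu\{\ell(x_1\cdots x_n)>T/\log T\}\le nQ\Big(\frac T{2n\log T}\Big)\le\frac{(\log T)^C}{T}w(T),\label{e:big}
\end{gather}
the latter for $n\le2\log^3T$ and $T$ large. We write $\hat\ff(t)=\int e^{-itu}\ff(u)\,du$.

\begin{lem}\label{l:low}
In each case of Theorem~\ref{t:cyl}, if $\hat\ff\in C_c^\infty(\R)$, then uniformly in $\rho,\tau$,
$$U*\ff(T)=c_\tau\hat\ff(0)\big(1+R(T)/\chi\big)+o(w(T)).$$
\end{lem}

\begin{proof}
As in operator renewal theory \cite{Sa,Go}, we use a Wiener lemma. Let $\cW$ consist of the strongly measurable functions $a$ on $\R$, with values in $\cH$ or in the bounded operators on $\cH$, for which
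$$[a](T):=\int_{|u|\ge T}\|a(u)\|\,du+(1+T)\sup_{|u|\ge T}\|a(u)\|\le C_aw(T)\qquad(T\ge0).$$
It contains the Schwartz functions. If $|u_1+\dots+u_j|\ge T$, then some $|u_i|\ge T/j$. So $\cW$ is closed under convolution, and $[b^{*j}](T)\le j^2\|b\|_{L^1}^{j-1}[b](T/j)$. In particular $\sum_{j\ge1}b^{*j}\in\cW$ if $b\in\cW$ and $\|b\|_{L^1}<1$.

Put $\bar a(T)=\int_T^\infty a$. For $a,b\in\cW$ we claim that
\begin{equation}\label{e:prod}
\overline{a*b}(T)=\bar a(T)\hat b(0)+\hat a(0)\bar b(T)+o(w(T)),
\end{equation}
uniformly for bounded $C_a,C_b$. The error is the double integral of $a(u)b(u')(1_{u+u'>T}-1_{u>T}-1_{u'>T})$. The integrand vanishes if $|u|,|u'|\le T/2$. The region $|u|,|u'|>T/2$ contributes $O(w(T)^2)$. If $|u'|\le T/2<|u|$, the integrand vanishes unless $|u-T|\le|u'|$. So this region contributes $O\big(w(T)T^{-1}\int_0^Tw\big)=o(w(T))$. The last region is symmetric, and \eqref{e:prod} follows.

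\smallskip\noindent\emph{Step 1: the transform of $\Lambda$.} Write $\cL_{it}=\sum_ee^{-it\ell(e)}S_e(t)$, where the $e$th term comes from the letter $e$. By \eqref{e:add} and \eqref{e:dist}, $S_e$ and each of its derivatives are $O(r_e^\de)$ on compact sets. Moreover
$$\frac{\cL_0-\cL_{it}}{it}=\sum_e\frac{1-e^{-it\ell(e)}}{it}S_e(0)+\sum_ee^{-it\ell(e)}\frac{S_e(0)-S_e(t)}{it}.$$
The first sum is the transform of $a_0(u)=1_{\{u\ge0\}}\sum_{\ell(e)>u}S_e(0)$. As $\|a_0(u)\|\le CQ(u)$, we have $a_0\in\cW$. Also $\Pi\bar a_0(T)\Pi=R(T)\Pi$.

Let $\zeta\in C_c^\infty(\R)$, with inverse transform $\check\zeta$. Then $\zeta(t)\Lambda(it)$ is the transform of $a=\check\zeta*a_0\Pi+a_1$, where for every $j$
$$\|a_1(u)\|\le C_j(1+|u|)^{-j}+C_j\sum_er_e^\de\,(1+|u-\ell(e)|)^{-j}.$$
Both the supremum and the integral of $\|a_1\|$ over $|u|\ge T$ are $O(w(T)/(1+T))$. Hence $a\in\cW$. If $\zeta(0)=1$, then \eqref{e:prod} gives
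\begin{equation}\label{e:taila}
\Pi\bar a(T)=R(T)\Pi+o(w(T)).
\end{equation}

\smallskip\noindent\emph{Step 2: inversion.} Take $\zeta=1$ near $\{0\}\cup\operatorname{supp}\hat\ff$. For $t_0\in\R$, Step 1 shows that
$$\zeta\big((t-t_0)/h\big)\big(I-\Lambda(it_0)^{-1}\Lambda(it)\big)$$
is the transform of some $b_h\in\cW$. The second factor is locally the transform of an integrable function and vanishes at $t_0$. So $\|b_h\|_{L^1}\to0$ as $h\to0$, by continuity of translation in $L^1$. For small $h$ we thus have $\Lambda(it)^{-1}=\sum_{j\ge0}\hat b_h(t)^j\Lambda(it_0)^{-1}$ near $t_0$. By a partition of unity, $\hat\ff(t)\Lambda(it)^{-1}g_{it}$ is the transform of a smooth $v\in\cW$, with $C_v$ independent of $\tau$.

\smallskip\noindent\emph{Step 3: the tail.} By \eqref{e:eta} and \eqref{e:fact}, $z\eta(z)$ is continuous up to the imaginary axis. Taking transforms of tempered distributions gives $(U*\ff)'=((I-\Pi)v')(\rho)+\Pi v$. We integrate from $-\infty$, where $U*\ff$ and $v$ tend to zero, and use $\|v(T)\|=O(w(T)/T)$:
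$$U*\ff(T)=\Pi\hat v(0)-\Pi\bar v(T)+o(w(T)),\qquad\Pi\hat v(0)=c_\tau\hat\ff(0).$$
The functions $a*v$ have transforms $\hat\ff(t)g_{it}$, so they form a bounded family of Schwartz functions. Applying $\Pi$ to \eqref{e:prod} and using \eqref{e:taila}, we get $R(T)\Pi\hat v(0)+\chi\Pi\bar v(T)=o(w(T))$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cyl}]
(a) The functions $\ff$ of Lemma~\ref{l:low} are dense in the Schwartz space, and $U$ is uniformly bounded on unit intervals. So $U*\kk*\varrho_h(T)-c_\tau/\de\to0$ uniformly, for each fixed $h$. Now use \eqref{e:sand}.

(b) Let $h=T^{-D}$, with $D>0$ so large that $h=o(w(T))$, and let $T'=T\pm h$. Fix $\ff$ with $\hat\ff\in C_c^\infty$ and $\hat\ff=1$ on $[-1,1]$. Lemma~\ref{l:low}, applied to $\kk*\ff$, and \eqref{e:Rslow} give
$$U*\kk*\ff*\varrho_h(T')=(c_\tau/\de)(1+R(T)/\chi)+o(w(T)).$$
By \eqref{e:sand} it remains to show that $U*\kk_h(T')=o(w(T))$, where $\kk_h=(\kk-\kk*\ff)*\varrho_h$. For every $j$ we have $|\kk_h(u)|\le C_j(1+|u|)^{-j}$ and $|\hat\kk_h(t)|\le C_j(1+h|t|)^{-j}$. Also $\hat\kk_h=0$ on $[-1,1]$.

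Let $n=\lceil\log^3T\rceil$ and split $U=U'+U''$ according to whether $|\om|<n$ or $|\om|\ge n$. The measure $U'$ has total mass $O(n)$. By \eqref{e:big} it gives mass $o(w(T))$ to $[T/2,\infty)$. Hence $U'*\kk_h(T')=o(w(T))$. By Fourier inversion, \eqref{e:eta} and Theorem~\ref{t:dol},
$$|U''*\kk_h(T')|\le C_j\int_1^\infty t^3e^{-cn/\log(2+t)}(1+ht)^{-j}\,dt.$$
The range $t\le h^{-2}$ contributes at most $T^Ce^{-c'\log^2T}$, and the rest is $O(h^{j-8})$. Both are $o(w(T))$ when $j$ is large.

(c) By Theorem~\ref{t:dol} and \eqref{e:fact}, $\eta$ is meromorphic near some strip $|\re z|\le\ep<\de$. Its only pole there is simple, at $0$, with residue $c_\tau$. Away from the pole it is $O(|z|^3)$. In the formula
$$U*\kk*\varrho_h(T)=\frac1{2\pi i}\int_{\re z=\ep}\frac{\eta(z)e^{zT}}{\de+z}\Big(\int e^{-zu}\varrho_h(u)\,du\Big)dz$$
move the contour to $\re z=-\ep$. This gives $c_\tau/\de+O(h^{-3}e^{-\ep T})$. Take $h=e^{-\ep T/4}$ in \eqref{e:sand}.
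\end{proof}

\section{Asymptotic Results for Multipliers; Concluding the Proofs}\label{s:mult}

\subsection{From Cylinders to Borel Sets and Periodic Points}\label{s:sum}
Assume one of the cases of Theorem~\ref{t:cyl}. Let $q\ge1$, $S\le T/2$ and $b=\mu\{\ell(x_1\cdots x_q)>S\}$. The number of words with $|\om|<q$ and $\ell(\om)\le T$ is
$$\sum_{|\om|<q,\ \ell(\om)\le T}r_\om^\de e^{\de\ell(\om)}\le Cq\,(e^{-\de T/2}+b)\,e^{\de T}.$$

Sort the longer words by their prefix $\tau$ of length $q$. The point attached to such a word lies in the connected set $\phi_\tau(X)$. Summing over the $\tau$ with $\phi_\tau(X)\subset B$ gives a lower bound, and summing over those with $\phi_\tau(X)\cap B\ne\emptyset$ gives an upper bound. For $\tau$ in the second family but not the first, $\phi_\tau(X)$ meets $\partial B$. So the total measure of these cylinders is $O(b')$, where $b'$ is the $\widetilde m$-measure of the closed $K\ka^q$-neighbourhood of $\partial B$.

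For preimages the summand is $N_\rho(\tau,T)$. For periodic words fix $\rho_\tau\in[\tau]$. A word $\om$ with prefix $\tau$ is periodic exactly when $\om\rho_\tau\in\Sigma$, and then $|\lam_p(\om)-\lam_{\rho_\tau}(\om)|\le K\theta^q$. So the summand lies between the numbers $N_{\rho_\tau}(\tau,T\pm K\theta^q)$. Also $\psi(\rho_\tau)m[\tau]=\mu[\tau](1+O(\theta^q))$.

Put $\cE_0=R(T)/\chi$ in case (b) and $\cE_0=0$ otherwise. By \eqref{e:defE}, the quantities $e^{-\de T}N_\rho(B,T)$ and $e^{-\de T}N_p(B,T)$ differ respectively from
$$\frac{\psi(\rho)\widetilde m(B)}{\de\chi}(1+\cE_0)\qquad\text{and}\qquad\frac{\widetilde\mu(B)}{\de\chi}(1+\cE_0)$$
by at most a constant times
\begin{equation}\label{e:total}
\theta^q+b'+q(e^{-\de T/2}+b)+\sup_{\rho,\tau}\ \sup_{|u-T|\le S+K}|\cE_{\rho,\tau}(u)-\cE_0|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:two}]
By Proposition~\ref{p:dich} we are in case (b). Take $q=\lceil\log^2T\rceil$ and $S=T/\log T$. Then $\theta^q$ and $b'$ decay faster than any power of $T$. By \eqref{e:Rslow} and \eqref{e:big}, the bound \eqref{e:total} is $o(w(T))$.

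For the last assertion use the gauge $w(T)=\max_{0\le y\le1}y^\beta R(yT)$. If $T^\beta R(T)$ is bounded, then $w=O(T^{-\beta})$. Otherwise $T^\beta R(T)$ tends to infinity along a sequence of times at which it equals its running maximum. At these times $w=R$, so the relative error is asymptotic to $R/\chi$ and is not $O(T^{-\beta})$.
\end{proof}

The converse part of Theorem~\ref{t:power} needs the following statement, which does not require analyticity. Its first half is a Markov renewal theorem of the type going back to Kesten \cite{Ke}.

\begin{prop}\label{p:first}
Let $\cS$ be a finitely irreducible attracting conformal GDMS. If it is regular and D-generic with $\chi<\infty$, then \eqref{e:pre} and \eqref{e:per} hold with error $o(e^{\de T})$ whenever $\widetilde m(\partial B)=0$. Conversely, these three conditions hold if $e^{-\de T}N_p(T)$ has a limit in $(0,\infty)$.
\end{prop}

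\begin{proof}
For the first half use case (a) in \eqref{e:total}, with $q,S$ as in the last proof. Conversely, such a limit cannot exist if all jumps of $N_p$ lie in a lattice. The limit also implies
$$\sum_{\ell(\om)\le T}r_\om^\de\ge\int_0^Te^{-\de u}dN_p(u)\ge cT$$
for large $T$. This excludes $\mathrm P(\de)<0$. The left side is then comparable to $\int\#\{n:\ell(x_1\cdots x_n)\le T\}\,d\mu$. If $\chi=\infty$, this is $o(T)$ by the ergodic theorem and bounded convergence. So $\chi<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:power}}
Assume (a). By Proposition~\ref{p:dich}, case (c) of Theorem~\ref{t:cyl} applies. Take $S=T/2$. Strong regularity gives $b\le C^qe^{-cT}$. If $q$ is a small multiple of $T$, then \eqref{e:total} is exponentially small. This proves \eqref{e:pre} and \eqref{e:per}, and hence (b). Note that these formulae hold for all real $T$, since they are trivial for $T<0$.

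Assume (b), with $\ep<\de$. By Proposition~\ref{p:first} the system is regular, $\chi<\infty$ and $c(\rho)=\psi(\rho)/\de\chi$. For $T\ge0$ we have
$$N_\rho(T)=1+\sum_{e\rho\in\Sigma}N_{e\rho}(T-\lam_\rho(e)),\qquad\psi(\rho)=\sum_{e\rho\in\Sigma}e^{-\de\lam_\rho(e)}\psi(e\rho).$$
Let $\nu$ be the finite measure with a mass $e^{-\de\lam_\rho(e)}$ at $\lam_\rho(e)$ for each such letter $e$. Insert (b) in the first identity and subtract the leading terms using the second. Letters with $\lam_\rho(e)>T$ contribute only to the second, so
$$\nu(T,\infty)\le Ce^{-\ep T}+C\int_{[0,T]}e^{-\ep(T-u)}d\nu(u).$$
For $0<\beta\le\ep/2$ put $I_y=\int_0^ye^{\beta T}\nu(T,\infty)\,dT$. Then, with $C'$ independent of $\beta$ and $y$,
$$I_y\le C'+C'\int_{[0,y]}e^{\beta u}d\nu(u)\le C'+C'\big(\nu(\R)+\beta I_y\big).$$
If $\beta C'\le1/2$, then $I_y$ is bounded in $y$. Hence $\sum_{e\rho\in\Sigma}r_e^{\de-\beta}<\infty$. By finite irreducibility, finitely many $\rho$ account for all letters. So $\cS$ is strongly regular.

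Suppose finally that $\lam_p$ is additive on $\cG$. This semigroup is freely generated by the set $\cG_1$ of its words containing $e_0$ exactly once. For $0<s<\de$ we have $\sum_\om r_\om^s=\infty$. By finite irreducibility $\sum_{\cG}e^{-s\lam_p}=\infty$, and so $\sum_{\cG_1}e^{-s\lam_p}\ge1$. As this holds for every such $s$, the inequality is strict.

Take $s=\de-\ep$ and a finite $\cG_0\subset\cG_1$ with $\Gamma=\sum_{\cG_0}e^{-s\lam_p}>1$. On products of $n$ elements of $\cG_0$ the function $\lam_p$ takes at most $(n+1)^{\#\cG_0}$ values. By (b), a value $T$ is taken by at most $Ce^{sT}$ periodic words. Thus $\Gamma^n\le C(n+1)^{\#\cG_0}$ for all $n$, which is impossible. So $\cS$ is nonlinear. \qed

\section{Asymptotic Results for Diameters}

Let $Y\subset X_{i(\rho_1)}$ have at least two points. Let $D_Y^\rho(B,T)$ count the words $\om$ with $\om\rho\in\Sigma$, $\pi(\om\rho)\in B$ and $\diam\phi_\om(Y)\ge e^{-T}$.

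\begin{thm}\label{t:diam}
Let $\cS$ satisfy Theorem~\ref{t:power}(a), and let $B$ be thin-bordered. There are $\ep>0$ and constants $C_\rho(Y)\asymp(\diam Y)^\de$ such that, uniformly in $\rho$, $Y$ and $T\in\R$,
$$D_Y^\rho(B,T)=C_\rho(Y)\widetilde m(B)e^{\de T}+O\big((e^T\diam Y)^{\de-\ep}\big).$$
\end{thm}

\begin{proof}
Put $d_\tau=\diam\phi_\tau(Y)$, which is comparable to $r_\tau\diam Y$ by bounded distortion. We may assume that $T_Y=T+\log\diam Y$ is large. If $|\tau|=q$, then \eqref{e:koebe} gives $d_{\om\tau}=d_\tau\exp(-\lam_{\tau\rho}(\om)+O(\ka^q))$. Sort the words by their suffix $\tau$ of length $q$, and apply \eqref{e:pre} to $N_{\tau\rho}(B,T+\log d_\tau+O(\ka^q))$. For some $s<\de$ we obtain
$$D_Y^\rho(B,T)=C_q\widetilde m(B)e^{\de T+O(\ka^q)}+O(C^qe^{sT_Y}),\qquad C_q=\frac1{\de\chi}\sum_{|\tau|=q,\ \tau\rho\in\Sigma}d_\tau^\de\,\psi(\tau\rho).$$
The error term also covers the words shorter than $q$, since $\sum_{|\om|\le q}r_\om^s\le C^q$. The eigenfunction equation for $\psi$ gives $C_{q+1}/C_q=e^{O(\ka^q)}$. So $C_q=C_\rho(Y)e^{O(\ka^q)}$ for some $C_\rho(Y)\asymp(\diam Y)^\de$. Take $q$ to be a small multiple of $T_Y$.
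\end{proof}

\part{Parabolic Conformal Graph Directed Markov Systems}

\section{Parabolic GDMSs; Preliminaries and Nonlinearity}

We recall what we need from \cite[\S9]{PU}. The alphabet $E$ is finite. The maps have H\"older derivatives with $0<|\phi_e'|\le1$ on $X_{t(e)}$, and for $d\ge2$ they are conformal near this set. For $a\in\Omega$ we have $A_{aa}=1$ and $|\phi_a'(x_a)|=1$, and $\phi_{a^n}(X)$ shrinks to $x_a$. The system $\cS^*$ has the alphabet
$$E_*=\{a^nb:\ a\in\Omega,\ n\ge1,\ b\ne a,\ A_{ab}=1\}\cup(E\setminus\Omega).$$
It is attracting and strongly regular, with the same $\de$. Moreover
\begin{equation}\label{e:parab}
r_{a^nb}\asymp n^{-(p_a+1)/p_a},\qquad\de>p_a/(p_a+1).
\end{equation}
Stars mark the objects attached to $\cS^*$. Its symbol space $\Sigma^*$ is identified with the set of sequences in $\Sigma$ not ending in any $a^\infty$, $a\in\Omega$. For $e\in E_*$ we write $|e|$ for its length in the alphabet $E$.

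A \emph{tail} is the empty word or a word $a^k$ with $a\in\Omega$. Every admissible word is uniquely $\om'\upsilon$, where $\om'$ is an $E_*$-word and $\upsilon$ is a tail. The constants in Theorem~\ref{t:par} are those of \cite{PU}: $m=m^*$, $\chi=\chi^*$, $\mu=\psi m$ and
\begin{equation}\label{e:psi}
\psi(\rho)=\sum_\upsilon e^{-\de\lam_\rho(\upsilon)}\psi^*(\upsilon\rho).
\end{equation}
Such sums run over the tails which may precede $\rho$. The measure $\mu$ is not rescaled, and it may be infinite.

\begin{prop}\label{p:parnl}
If $\cS$ is analytic, then $\cS^*$ is uniformly nonlinear.
\end{prop}

\begin{proof}
Otherwise \eqref{e:cob} holds for $\cS^*$. Fix $a\in\Omega$ and $b\ne a$ with $A_{ab}=1$. Choose $E_*$-words $\xi,\xi'$ such that $g_n=\xi\,a^nb\,\xi'\in\cG$ for all $n\ge1$. Let $c_n$ be the constant in \eqref{e:cob} for $g_n$. Put
$$F_1=\log|\phi_\xi'|+F\circ\phi_\xi,\qquad\Psi=\log|\phi_a'|+F_1\circ\phi_a-F_1.$$
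By the chain rule, $\Psi=c_{n+1}-c_n$ on $\phi_{a^nb\xi'}(X)$, a set with nonempty interior. If $d\ge2$, then $\Psi$ is real-analytic near the connected set $X_{t(a)}$. If $d=1$, it is continuous on this interval and real-analytic on each side of $x_a$. In both cases $c_{n+1}-c_n=\Psi(x_a)=0$. But $c_n=-\lam_p(g_n)\to-\infty$ by \eqref{e:parab}, a contradiction.
\end{proof}

Hence Theorem~\ref{t:cyl}(c), formula \eqref{e:pre} and the proof of Theorem~\ref{t:diam} apply to $\cS^*$. We need two more estimates. For $\rho\in[a^nb]$ we have $e^{-\lam_\rho(a^k)}\asymp(n/(n+k))^{(p_a+1)/p_a}$. For $\rho_1\ne a$ we have $e^{-\lam_\rho(a^k)}\asymp k^{-(p_a+1)/p_a}$. So for $s\le\de$ close to $\de$,
\begin{equation}\label{e:tails}
\sum_\upsilon\sup_{\rho\in[e]}e^{-s\lam_\rho(\upsilon)}\asymp|e|,\qquad\text{and}\qquad\psi\asymp|e|\ \text{ on }[e]\qquad(e\in E_*).
\end{equation}
Next, if $x,y\in\Sigma^*$ share their first $q\ge1$ letters of $E_*$, then for every word $\om$ that may precede them,
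\begin{equation}\label{e:pardist}
|\lam_x(\om)-\lam_y(\om)|+|\log\psi(x)-\log\psi(y)|\le C\ka^{q/2}.
\end{equation}
To see this, call a maximal block $a^n$, $a\in\Omega$, or a single letter of $E\setminus\Omega$, a run. Each $E_*$-letter contains the start of a run and meets at most two runs. So after adding or deleting two initial runs, or parts of them, $x$ and $y$ still share at least $q/2-2$ letters of $E_*$. Write $\om=\om'\upsilon$. Then \eqref{e:dist} for $\cS^*$ controls $\lam_{\upsilon x}(\om')$ and $\log\psi^*(\upsilon x)$. If $\upsilon=a^k$, write $x=a^jbx'$ with $j\ge0$ and $b\ne a$. Then $\lam_x(\upsilon)=\lam_{x'}(a^{k+j}b)-\lam_{x'}(a^jb)$, and both terms are uniformly H\"older in $\pi x'$. After replacing $\ka$ by a larger number less than $1$, this and \eqref{e:psi} give \eqref{e:pardist}.

\section{Asymptotic Results for Multipliers and Diameters}\label{s:parcount}

\begin{proof}[Proof of Theorem~\ref{t:par}]
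Throughout, $s<\de$ is sufficiently close to $\de$.

(a) We have $N_\rho(B,T)=\sum_\upsilon N^*_{\upsilon\rho}(B,T-\lam_\rho(\upsilon))$. Formula \eqref{e:pre} for $\cS^*$ is uniform in the base point and valid for all real $T$. Its main terms add up correctly by \eqref{e:psi}, and its errors are summable by \eqref{e:tails}.

(b) Let $\tau$ be a word of $q$ letters of $E_*$, with first letter $\tau_1\in E_*$, and fix $\rho_\tau\in[\tau]\cap\Sigma^*$. By \eqref{e:pardist}, the number $N_p(\tau,T)$ of periodic words with prefix $\tau$ and $\lam_p\le T$ lies between the sums
$$\sum_\upsilon N^*_{\upsilon\rho_\tau}\big(\tau,T-\lam_{\rho_\tau}(\upsilon)\pm C\ka^{q/2}\big).$$
Theorem~\ref{t:cyl}(c), together with \eqref{e:psi}--\eqref{e:pardist}, now gives
\begin{equation}\label{e:parcyl}
N_p(\tau,T)=\frac{\mu[\tau]}{\de\chi}\,e^{\de T+O(\ka^{q/2})}+O\big(|\tau_1|\,(r_\tau e^T)^s\big).
\end{equation}

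Let $E_B$ be the set of $e\in E_*$ for which $\phi_e(X)$ meets $\overline B$. If $x_a\notin\overline B$, it contains only finitely many letters $a^nb$. So \eqref{e:parab} and the hypothesis give $\sum_{E_B}|e|r_e^s<\infty$. We sum \eqref{e:parcyl} over the two families of Section~\ref{s:sum}. Only words with $\tau_1\in E_B$ occur, and the error terms add up to $O(C^qe^{sT})$.

The words not yet counted are $\om=\om'\upsilon$, where $\om'$ has between $1$ and $q-1$ letters of $E_*$, the first of them in $E_B$. For these words $e^{-s\lam_p(\om)}\le r_{\om'}^se^{-s\lam_{\om^\infty}(\upsilon)}$. By \eqref{e:tails} their number is also $O(C^qe^{sT})$.

Finally, $|e|\le Cr_e^{-1}$, so $\psi^{1+\de-s}$ is $m$-integrable on $\bigcup_{E_B}[e]$. By H\"older's inequality, the cylinders $[\tau]$ for which $\phi_\tau(X)$ meets $\partial B$ have total $\mu$-measure $O(e^{-cq})$. Taking $q$ to be a small multiple of $T$ proves \eqref{e:per}.

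(c) Apply \eqref{e:parcyl} with $q=1$, and note that $\mu[e]\asymp|e|r_e^\de$. The number $N_p(e,T)$ vanishes if $r_ee^T<1$. It is $O(|e|(r_ee^T)^\de)$ otherwise, and it is comparable to this bound once $r_ee^T$ exceeds a fixed constant. Summing over $e\in E_*$ with \eqref{e:parab} gives
$$N_p(T)\asymp e^{\de T}\sum_{a\in\Omega}\ \sum_{n\le e^{p_aT/(p_a+1)}}n^{1-\de(p_a+1)/p_a}$$
for large $T$. The assertion follows.
\end{proof}

\begin{rem}\label{r:diam}
For diameters, $D_Y^\rho(B,T)$ is the sum over tails $\upsilon$ of the corresponding counts for $\cS^*$, with base point $\upsilon\rho$ and set $\phi_\upsilon(Y)$. Theorem~\ref{t:diam} is uniform in these data. So for $\rho\in\Sigma^*$ and thin-bordered $B$ we have
$$D_Y^\rho(B,T)=C_\rho(Y)\widetilde m(B)e^{\de T}+O(e^{(\de-\ep)T})$$
whenever $\sum_\upsilon(\diam\phi_\upsilon(Y))^s<\infty$ for some $s<\de$.
\end{rem}

\end{document}
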